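\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\HH{\mathfrak H}\def\cP{\mathcal P}\def\cZ{\mathcal Z}\def\cD{\mathcal D}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cQ{\mathcal Q}
\def\cS{\mathcal S}\def\cI{\mathcal I}\def\cY{\mathcal Y}\def\HS{\mathrm{HS}}

\begin{document}

\title{Path-by-path uniqueness for stochastic evolution equations with bounded measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Mathematics Subject Classification (2020):} 60H15, 60H50, 60G15, 35R60.

\smallskip
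\noindent{\bf Key words:} regularization by noise, path-by-path uniqueness, Ornstein--Uhlenbeck processes, dimension-free estimates.

\medskip
\noindent{\bf Abstract:} We study evolution equations driven by a cylindrical Wiener process on a Hilbert space $H$, with a bounded Borel drift taking values in $H$. For every initial datum and almost every noise path, we prove that the equation has exactly one solution. This extends Davie's theorem to infinite dimensions with no decay condition on the components of the drift. It also removes the exceptional set of initial data from the pathwise uniqueness theorem of Da Prato, Flandoli, Priola and R\"ockner. The main tool is a dimension-free averaging estimate which is uniform over anticipating perturbations of the Ornstein--Uhlenbeck process.

\section{Introduction}

Let $W$ be a cylindrical Wiener process on a real separable Hilbert space $H$, and consider
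\begin{equation}\label{sde}
dX_t=AX_t\,dt+F(t,X_t)\,dt+dW_t,\qquad X_0=x .
\end{equation}
Here $A$ generates a semigroup $S(t)$ and $F$ is only measurable. Stochastic heat equations with nonlocal discontinuous reaction terms have this form, and so do infinite systems of interacting diffusions. With $\eta_t=S(t)x$ and $Z_t=\int_0^tS(t-s)\,dW_s$, the mild form of \eqref{sde} is
\begin{equation}\label{mild}
X_t=\eta_t+\int_0^tS(t-s)F(s,X_s)\,ds+Z_t .
\end{equation}
For a fixed path of $Z$ this is a deterministic integral equation. Our purpose is to show that it has exactly one solution for almost every such path. This property is called \emph{path-by-path uniqueness}. It is stronger than pathwise uniqueness, because the competing solutions need not be adapted. We work under the following assumptions.

\begin{hypothesis}\label{hy}
(i) $S(t)$ is a strongly continuous semigroup on $H$. We set $M=\sup_{t\le1}\|S(t)\|$.

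(ii) $H$ is continuously embedded in a separable Banach space $E$, and $Z$ has continuous paths in $E$. Precisely, there is a continuous $E$-valued process $Z$ with $\ell(Z_t)=\int_0^t\langle S(t-s)^*\ell,dW_s\rangle$ for all $\ell\in E^*$, where $\ell|_H$ is identified with a vector of $H$.

(iii) $F:[0,\infty)\times E\to H$ is Borel and bounded.
\end{hypothesis}

The basic example is $E=H$, with $A$ self-adjoint and negative and $(-A)^{-1+\delta}$ of trace class for some $\delta\in(0,1)$; see \cite{DZ}. Another is the system $dX^i=F^i(t,X)dt+dW^i$, $i\in\mathbb N$, with $\sum_i|F^i|^2$ bounded. There $H=\ell^2$, $A=0$, and $E$ is a weighted $\ell^2$ space.

By a solution of \eqref{mild} on $[0,t]$ we mean a continuous $E$-valued path satisfying it. Theorem \ref{main} states that, for \emph{every} continuous $\eta:[0,\infty)\to E$, almost surely \eqref{mild} has exactly one solution on each interval $[0,t]$. This solution is adapted to $W$ and is stable under perturbations of the initial datum in $H$. Theorem \ref{local} treats drifts that are only bounded on bounded sets. Both rest on Theorem \ref{avg}. Its simplest case concerns a Brownian motion in $\R^d$ and a Borel map $f:[0,1]\times\R^d\to\R^d$ with $|f|\le1$:
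\begin{equation}\label{simple}
\Big\|\sup_{|h|\le\rho}\Big|\int_0^1\big[f(u,W_u+h)-f(u,W_u)\big]du\Big|\,\Big\|_{L^p(\Omega)}\le C\sqrt p\,\rho .
\end{equation}
The supremum is inside the norm, and $C$ does not depend on $d$.

We now review earlier work. In finite dimensions, pathwise uniqueness for bounded Borel drifts is due to Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. Path-by-path uniqueness is due to Davie \cite{Da}; see also \cite{Sh}. For heat equations whose drift acts pointwise on the solution, the corresponding results are in \cite{GP} and \cite{BM}. General infinite-dimensional drifts are treated under H\"older conditions in \cite{DF}, \cite{CDF} and \cite{ABGS}.

The two closest results concern measurable drifts and self-adjoint $A$. Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR,DFPR2} proved pathwise uniqueness in the basic example, but only for almost every $x$ with respect to the Gaussian invariant measure. Wresch \cite{Wr} proved path-by-path uniqueness when the components of $F$ decay faster than exponentially. To our knowledge, both pathwise uniqueness for all $x$ and path-by-path uniqueness without decay have remained open. Theorem \ref{main} settles both, and needs no symmetry, analyticity or invariant measure.

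Our argument shares some devices with the method used by Priola \cite{Pr} to prove Schauder estimates for degenerate Kolmogorov operators. There, a drift lying in the range of the noise is removed by Girsanov's theorem. Derivatives of expectations are written with centred weights, whose size is a minimal control energy. An increment of size $\rho$ is then estimated by separating the time scales above and below $\rho^2$. We make the same separation for the random functional in \eqref{simple} instead of a semigroup. Centred weights handle the scales above $\rho^2$.

Below $\rho^2$ a new argument is needed. Davie takes a union bound over a net of shifts, and the ball of $H$ has no finite net. We replace the maximum by the logarithm of a Gaussian integral, as in the PAC-Bayesian bounds of Catoni and Giulini \cite{CG}; for multiscale bounds of that kind see \cite{AB}. Used separately at each scale, this device costs $\rho$ per scale, and there are infinitely many scales. The key observation (Lemma \ref{max}) is that, by Nelson's hypercontractivity, the cost has to be paid only once. The link between hypercontractivity and suprema with quadratic penalty goes back to \cite{BGL}.

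Three further ideas are borrowed. Lemma \ref{dec} is a finite range decomposition in the spirit of \cite{BGM}. The passage from first moments to Gaussian tails follows L\^e \cite{Le}. The reduction to an equation along a Gaussian path, and the final doubling argument, follow Davie \cite{Da}.

Section 2 contains preliminaries. Section 3 proves the averaging estimate and Section 4 the uniqueness theorem. Section 5 deals with unbounded drifts. Throughout, $K=2\sup|F|$. The letter $C$ denotes constants that depend only on $M$ and $K$ and may vary from line to line.

\section{Preliminaries and notation}

We write $|\cdot|$ for Hilbert norms, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. The completed filtration of $W$ is $(\cF_t)$. Set $\HH=L^2(0,\infty;H)$ and
\[
J_u\phi=\int_0^uS(u-v)\phi_v\,dv\quad(\phi\in\HH),\qquad Q_u=J_uJ_u^*=\int_0^uS(\sigma)S(\sigma)^*d\sigma .
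\]

We use two kinds of Gaussian averages. First, let $\pi:E\to\R^N$ be linear and continuous; we also write $\pi$ for its restriction to $H$. Let $\varphi:\R^N\to\R^{N'}$ be smooth and bounded with bounded derivatives. For a bounded operator $V\ge0$ on $H$, let $G_V\varphi$ be the convolution of $\varphi$ with the Gaussian law of covariance $\pi V\pi^*$. Put $\nabla\varphi=D\varphi\circ\pi$, and $|D|_V^2=\mathrm{Tr}(DVD^*)$ for $D:H\to\R^{N'}$. If $b=(\pi V\pi^*)^{1/2}$ and $\xi$ is standard Gaussian, integration by parts gives
\[
DG_V\varphi(x)\,be_i=\E\big[(\varphi(x+b\xi)-G_V\varphi(x))\,\xi_i\big].
\]
By Bessel's inequality,
\begin{equation}\label{bessel}
|\nabla G_V\varphi|_V^2\le G_V|\varphi|^2-|G_V\varphi|^2 .
\end{equation}

Second, on a finite-dimensional Euclidean space let $R_\tau\psi(y)=\E\,\psi(y+\sqrt\tau\xi)$. The Cameron--Martin formula reads $R_\tau\psi(y)=\E[\psi(\sqrt\tau\xi)\mathcal E]$ with $\mathcal E=\exp(\langle y,\xi\rangle/\sqrt\tau-|y|^2/2\tau)$. With Jensen's inequality it gives, for real $\psi$,
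\begin{equation}\label{gibbs}
R_\tau\psi(y)\le\tau\log R_\tau e^{\psi/\tau}(0)+|y|^2/2 .
\end{equation}
The weight $\mathcal E-1$ is centred and has variance $e^{|y|^2/\tau}-1$. Hence the Cauchy--Schwarz and Gaussian Poincar\'e inequalities give, for vector-valued $\psi\in C^1_b$,
\begin{equation}\label{centre}
|R_\tau\psi(y)-R_\tau\psi(0)|^2\le\tau\,e^{|y|^2/\tau}\,R_\tau\|D\psi\|_{\HS}^2(0).
\end{equation}

Let $0<\tau'\le\tau$, $p>1$ and $q-1=(p-1)\tau/\tau'$. Nelson's theorem \cite{Ne} says that
\[
\big(R_{\tau'}|R_{\tau-\tau'}g|^q(0)\big)^{1/q}\le\big(R_\tau|g|^p(0)\big)^{1/p}.
\]
Take $g=e^{\psi/(p\tau)}$ with $R_\tau|\psi|(0)<\infty$, and use $R_{\tau-\tau'}g\ge\exp(R_{\tau-\tau'}\psi/(p\tau))$. Letting $p\to\infty$, Fatou's lemma yields
\begin{equation}\label{hyper}
\tau'\log R_{\tau'}\exp\big(R_{\tau-\tau'}\psi/\tau'\big)(0)\le\tau\log R_\tau e^{\psi/\tau}(0).
\end{equation}

Next we describe the perturbations of $Z$ that will occur. Let $0<t-s\le1$. A path $z:[s,t]\to H$ is \emph{controlled} if $z_u=S(u-s)z_s+\int_s^uS(u-v)\phi_v\,dv$ with $\phi$ measurable and $|\phi|\le K$. Put
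\[
z_{v,u}=z_u-S(u-v)z_v,\qquad [z]_{s,t}^2=\iint_{s<v<u<t}\frac{|z_{v,u}|^2}{(u-v)^2}\,dv\,du .
\]
This is finite, since $|z_{v,u}|\le MK(u-v)$. For $0<\rho\le1/2$ let
\[
\cZ_{s,t}(\rho)=\big\{z\text{ controlled}:\ \sup|z|\le\rho,\ \ \log_2(1/\rho)\,[z]_{s,t}^2\le\rho^2\big\}.
\]
These classes contain $0$ and are stable under restriction to subintervals.

The last task of this section is to parametrize $\cZ_{0,L}(\rho)$ by points of a Hilbert ball. Assume $4\rho^2<L\le1$ and set
\[
U=[L/2,L),\qquad\delta_j=5^{-j}L/4,\qquad n=\min\{j:\delta_j\le\rho^2\}.
\]
Then $1\le n\le\log_2(1/\rho)$ and $\rho^2<5\delta_n$. Let $\cD_j$ be the partition of $U$ into intervals of length $\delta_j$, and let $I_j(u)\in\cD_j$ be the one containing $u$. For $I=[a,a+\delta_j)\in\cD_j$ put
\[
t_I=a-\delta_j,\qquad I^-=[a-2\delta_j,a-\delta_j],\qquad I^*=[a-2\delta_j,a+\delta_j]\subset[0,L].
\]
Let $w_0=1$ and $w_j=1/n$ for $1\le j\le n$, so that $\sum w_j=2$. Let $\cP$ be the Hilbert space of families $y$ made of vectors $h_I\in H$ ($I\in\cD_j$, $j\le n$) and functions $\psi_I\in L^2(I^*;H)$ ($I\in\cD_n$). Its norm, and the maps $\Theta_u:\cP\to H$ for $u\in U$, are
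\[
|y|^2=\sum_{j=0}^n\frac1{w_j}\sum_{I\in\cD_j}|h_I|^2+\delta_n\sum_{I\in\cD_n}|\psi_I|^2,\qquad
\Theta_uy=\sum_{j=0}^nS(u-t_{I_j(u)})h_{I_j(u)}+J_u\psi_{I_n(u)} .
\]
With $\sigma_j=u-t_{I_j(u)}\in[\delta_j,2\delta_j)$ we have
\begin{equation}\label{theta}
\Theta_u\Theta_u^*\le\sum_{j=0}^nw_jS(\sigma_j)S(\sigma_j)^*+\delta_n^{-1}Q_{3\delta_n}.
\end{equation}

\begin{lemma}\label{par}
For each $z\in\cZ_{0,L}(\rho)$ there is $y(z)\in\cP$ with $|y(z)|\le C\rho$ and $z_u=\Theta_uy(z)$ for all $u\in U$.
\end{lemma}

\begin{proof}
For $u\in I\in\cD_j$ let $z^j_u=\delta_j^{-1}\int_{I^-}S(u-v)z_v\,dv$. If $j=0$, then $z^0_u=S(u-t_I)h_I$ with $|h_I|\le M\rho$; there are two such intervals. If $j\ge1$ and $I\subset\hat I\in\cD_{j-1}$, then
\[
z^j_u-z^{j-1}_u=S(u-t_I)h_I,\qquad h_I=\frac1{5\delta_j^2}\iint_{\hat I^-\times I^-}S(t_I-v)\,z_{v',v}\,dv'dv .
\]
On $\hat I^-\times I^-$ we have $3\delta_j\le v-v'\le13\delta_j$. Hence these rectangles have disjoint interiors as $j$ and $I$ vary. By Jensen's inequality, $\sum_{j\ge1}\sum_I|h_I|^2\le34M^2[z]_{0,L}^2\le C\rho^2/n$.

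Finally, for $u\in I\in\cD_n$,
\[
z_u-z^n_u=\delta_n^{-1}\int_{I^-}z_{v,u}\,dv=J_u(\chi_I\phi),
\]
where $0\le\chi_I\le1_{I^*}$ does not depend on $u$. Take $\psi_I=\chi_I\phi$. Then $\delta_n\sum_I|\psi_I|^2\le3K^2\rho^2$.
\end{proof}

\section{Estimates on averages along the Ornstein--Uhlenbeck process}

For a bounded Borel $f:[s,t]\times E\to H$ define
\[
\Gamma_{s,t}(f,\rho)=\sup_{z\in\cZ_{s,t}(\rho)}\Big|\int_s^t\big[f(u,Z_u+z_u)-f(u,Z_u)\big]du\Big| .
\]
This is the supremum of a Borel function over a Borel set of pairs $(z_s,\phi)$. It is therefore a universally measurable function of the path of $Z$; see \cite{Ke}. This section is devoted to the following estimate.

\begin{theorem}\label{avg}
Let $f$ be Borel with $|f|\le1$. For $0<t-s\le1$, $0<\rho\le1/2$ and every integer $p\ge1$,
\begin{equation}\label{avgeq}
\|\Gamma_{s,t}(f,\rho)\|_p\le C\rho\sqrt{p\,(t-s)} .
\end{equation}
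\end{theorem}

\begin{remark}
If $A=0$, constant paths are controlled and have $[z]_{s,t}=0$. This gives \eqref{simple}, which is trivial for $\rho>1/2$. The theorem compares $Z+z$ only with $Z$. It does not assert continuity of the integral at an anticipating $z$, and we shall not need that.
\end{remark}

Three lemmas prepare the proof. The first splits the noise into scales by a control argument.

\begin{lemma}\label{dec}
There are operators $\Pi_j\ge0$ on $\HH$, $j\ge0$, with $\sum_j\Pi_j\le\mathrm{Id}$ and the following properties. Put $\Sigma_j(u)=J_u\Pi_jJ_u^*$, $V_j(u)=\sum_{i\ge j}\Sigma_i(u)$ and $c_0=20M^2$. Then for $u,u'\in U$:

{\rm(i)} $J_u\Pi_jJ_{u'}^*=0$ if $|u-u'|>\delta_j$;

{\rm(ii)} $\delta_jS(\sigma)S(\sigma)^*\le c_0\Sigma_j(u)$ if $\delta_j\le\sigma\le3\delta_0$;

{\rm(iii)} $Q_{\delta_j}\le4c_0V_{j+1}(u)$.
\end{lemma}

\begin{proof}
Let $a\in\{0,\frac12\}$. The positive points of $(\mathbb Z+a)\delta_j$ cut $(0,\infty)$ into cells of level $j$. These grids increase with $j$, because $5$ is odd. Let $P^a_j$ be the orthogonal projection onto the $\phi\in\HH$ such that $J_v\phi=0$ at every grid point $v$ of level $j$. Equivalently, $\int_\alpha^\beta S(\beta-v)\phi_v\,dv=0$ for each cell $[\alpha,\beta]$. Thus $P_j^a$ acts separately on each cell of level $j$, and it decreases with $j$. Define
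\[
\Pi^a_j=P^a_j-P^a_{j+1},\qquad\Pi_j=\tfrac12(\Pi^0_j+\Pi_j^{1/2}).
\]
The vector $J_u\Pi^a_j\phi$ depends only on the restriction of $\phi$ to the cell of level $j$ containing $u$. Since $\Pi_j^a$ is a projection, (i) follows.

For (ii), choose $a$ so that $u$ is at distance at least $\delta_j/4$ from the grid of level $j$. Let $c$ be the cell of level $j+1$ containing $u$, and let $c_-,c_+$ be its left and right neighbours. All three lie in one cell of level $j$. Given $h\in H$, set
\[
\phi_v=\delta_{j+1}^{-1}\big(1_{c_-}(v)-1_{c_+}(v)\big)\,S(v-u+\sigma)h .
\]
Here $0\le v-u+\sigma\le1$ on $c_-\cup c_+$. We have $J_u\phi=S(\sigma)h$, and $J_v\phi=0$ outside the interior of $c_-\cup c\cup c_+$. So $P^a_j\phi=\phi$. Moreover $P^a_{j+1}\phi$ vanishes on $c$, so $J_uP^a_{j+1}\phi=0$. Hence
\[
J_u\Pi^a_j\phi=S(\sigma)h,\qquad|\phi|^2\le10M^2\delta_j^{-1}|h|^2 .
\]
By duality, $\delta_j|S(\sigma)^*e|^2\le10M^2|\Pi^a_jJ_u^*e|^2$ for all $e\in H$, which gives (ii). For (iii), integrate (ii) at level $i$ over $\sigma\in[\delta_i,\delta_{i-1}]$ and sum over $i\ge j+1$.
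\end{proof}

The second lemma takes the place of Davie's union bound. Let $B_\theta$ be a cylindrical Wiener process on $\HH$ with respect to a filtration $(\cG_\theta)$.

\begin{lemma}\label{max}
Let $\cY$ be a finite subset of the ball $\{|y|\le\varrho\}$ of a finite-dimensional Euclidean space $\cP_0$. Let $\tau:[\theta',\theta'']\to(0,\varrho^2]$ be continuous and nonincreasing. Let $v_\theta(y):\HH\to\R^{N'}$, $y\in\cP_0$, be uniformly bounded linear maps, jointly measurable for the predictable and Borel $\sigma$-fields. Put
\[
\cM(y)=\int_{\theta'}^{\theta''}R_{\tau_\theta}v_\theta(y)\,dB_\theta,\qquad
\cQ(y)=\int_{\theta'}^{\theta''}\frac1{\tau_\theta}R_{\tau_\theta}\|v_\theta\|_{\HS}^2(y)\,d\theta .
\]
Then $\E\max_{\cY}|\cM|\le2\varrho\,(\E\max_{\cY}\cQ)^{1/2}$.
\end{lemma}

\begin{proof}
For bounded Borel $\psi$, $R_\tau\psi(y)$ is continuous in $\tau>0$. By approximation it suffices to treat a step function, $\tau=\tau_i$ on $(\theta_{i-1},\theta_i]$ with $\tau_1\ge\dots\ge\tau_k>0$.

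Fix $\kappa>0$ and work on $\cP_0\times\R^{N'}$, with points $\bar y=(y,y')$. Put $\bar v_\theta(\bar y)=(\kappa\varrho)^{-1}v_\theta(y)^*y'\in\HH$ and take jointly measurable versions of
\[
h_i(\bar y)=\int_{\theta_{i-1}}^{\theta_i}\langle\bar v_\theta(\bar y),dB_\theta\rangle-\frac1{2\tau_i}\int_{\theta_{i-1}}^{\theta_i}|\bar v_\theta(\bar y)|^2d\theta .
\]
Then $\E[e^{h_i(\bar y)/\tau_i}\,|\,\cG_{\theta_{i-1}}]=1$. Also $\E|h_i(\bar y)|$ grows at most quadratically in $\bar y$, which justifies the Gaussian averages below. Define
\[
\Psi_1=h_1,\qquad\Psi_i=R_{\tau_{i-1}-\tau_i}\Psi_{i-1}+h_i,\qquad\Phi_i=\tau_i\log R_{\tau_i}e^{\Psi_i/\tau_i}(0).
\]
Each $\Phi_i$ is bounded below by the integrable variable $R_{\tau_i}\Psi_i(0)$. Jensen's inequality gives $\E\Phi_1\le0$. For $i\ge2$, its conditional form and \eqref{hyper} give
\[
\E[\Phi_i\,|\,\cG_{\theta_{i-1}}]\le\tau_i\log R_{\tau_i}\exp\big(R_{\tau_{i-1}-\tau_i}\Psi_{i-1}/\tau_i\big)(0)\le\Phi_{i-1}.
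\]
Thus $\E\Phi_k\le0$. By \eqref{gibbs}, for each $\bar y$, almost surely,
\[
\sum_iR_{\tau_i}h_i(\bar y)=R_{\tau_k}\Psi_k(\bar y)\le\Phi_k+|\bar y|^2/2 .
\]

Take $\bar y=(y,\varrho e)$, with $y\in\cY$ and $e$ in a countable dense set of unit vectors. Then $R_\tau\bar v(\bar y)=\kappa^{-1}(R_\tau v(y))^*e$. Since $\tau\le\varrho^2$,
\[
R_\tau|\bar v|^2(\bar y)=\kappa^{-2}R_\tau\big(|v^*e|^2+\tau\varrho^{-2}\|v\|_{\HS}^2\big)(y)\le2\kappa^{-2}R_\tau\|v\|_{\HS}^2(y).
\]
The stochastic Fubini theorem now gives $\kappa^{-1}|\cM(y)|-\kappa^{-2}\cQ(y)\le\Phi_k+\varrho^2$. Hence $\E\max|\cM|\le\kappa^{-1}\E\max\cQ+\kappa\varrho^2$. Optimize in $\kappa$.
\end{proof}

We call $f$ \emph{elementary} if $f(u,x)=f_u(\pi x)$, where $\pi:E\to\R^N$ is linear and continuous and $f_u:\R^N\to\R^{N'}\subset H$ is Borel in $u$ and smooth, with $|f_u|\le1$ and each derivative bounded uniformly in $u$.

\begin{lemma}\label{first}
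Let $f$ be elementary, $L\le1$, and let $\cZ\subset\cZ_{0,L}(\rho)$ be finite. Then
\[
\E\max_{z\in\cZ}\Big|\int_0^L\big[f(u,Z_u+z_u)-f(u,Z_u)\big]du\Big|\le C\rho\sqrt L .
\]
\end{lemma}

\begin{proof}
It suffices to bound the integral over $U=[L/2,L)$: one then replaces $L$ by $2^{-i}L$ and sums over $i\ge0$. That integral has norm at most $L$, so we may assume $4\rho^2<L$.

Let $\cY$ consist of $0$ and the points $y(z)$, $z\in\cZ$, of Lemma \ref{par}. It lies in a ball of radius $\varrho=C\rho\ge\rho$. Let $\cP_0$ be its span. Let $\Xi(u)\le\Theta_u\Theta_u^*$ be the covariance of $\Theta_u\xi$, for $\xi$ standard Gaussian in $\cP_0$.

\smallskip
\noindent{\it Step 1. Revealing the noise scale by scale.}
For $\theta\in[j,j+1)$ put $\Pi_\theta=\Pi_j$ and $\Sigma_\theta=\Sigma_j$, and let $V_\theta=\int_\theta^\infty\Sigma_\vartheta\,d\vartheta$. Let $Y_0(u)$, $u\in U$, be a $\cG_0$-measurable centred Gaussian process with covariance $\pi J_u(\mathrm{Id}-\sum_j\Pi_j)J_{u'}^*\pi^*$. Taking jointly measurable versions, set
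\[
Y_\theta(u)=Y_0(u)+\int_0^\theta\pi J_u\Pi_\vartheta^{1/2}\,dB_\vartheta .
\]
Then $Y_\infty$ has the law of $\pi Z$ on $U$. So we must bound $\E\max_{\cY}|\cI_\infty(y)-\cI_\infty(0)|$, where
\[
\cI_\infty(y)=\int_Uf_u\big(Y_\infty(u)+\pi\Theta_uy\big)du,\qquad\cI_\theta(y)=\E[\cI_\infty(y)\,|\,\cG_\theta].
\]

Let $j\ge n$. Lemma \ref{dec} gives $Q_{3\delta_n}\le3c_0(\delta_n/\delta_j)\Sigma_j+4c_0V_{j+1}$. With \eqref{theta} this yields
\begin{equation}\label{dom}
\delta_j\Xi\le5c_0\big(\Sigma_j+5^{n-j}V_{j+1}\big)\le5c_0V_j,\qquad Q_{3\delta_n}\le4c_0V_n .
\end{equation}
Define $\tau_\theta=(50c_0)^{-1}\delta_0\,5^{-\max(\theta,n)}$. Then $\tau_n\le\varrho^2\le C\tau_n$. Applying \eqref{dom} at levels $j+1$ and $j$, we get for $\theta\in(j,j+1)$, $j\ge n$,
\begin{equation}\label{dom2}
\tau_\theta\Xi\le\tfrac12V_\theta,\qquad|\dot\tau_\theta|\,\Xi\le\tfrac15\big(\Sigma_\theta+5^{n-j}V_\theta\big).
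\end{equation}
The first inequality extends to all $\theta\ge0$, by continuity and because $V_\theta\ge V_n$ for $\theta\le n$.

We may therefore define $\varphi_{\theta,u}=G_{V_\theta(u)-\tau_\theta\Xi(u)}f_u$. Let $g_\theta(u,y)$ and $g'_\theta(u,y)$ be the values of $\varphi_{\theta,u}$ and $\nabla\varphi_{\theta,u}$ at $Y_\theta(u)+\pi\Theta_uy$. Applying $R_{\tau_\theta}$ in $y$ restores the covariance that we subtracted. Together with \eqref{bessel} and \eqref{dom2}, this gives
\begin{equation}\label{g}
\cI_\theta=R_{\tau_\theta}\int_Ug_\theta(u,\cdot)\,du,\qquad|g_\theta|\le1,\qquad|g'_\theta|_{V_\theta}^2\le2 .
\end{equation}
We shall also use a consequence of the Cauchy--Schwarz inequality. If vectors $x_u$ of a Hilbert space are orthogonal whenever $|u-u'|>\delta$, then
\begin{equation}\label{orth}
\Big|\int x_u\,du\Big|^2\le2\delta\int|x_u|^2du .
\end{equation}

\smallskip
\noindent{\it Step 2. The scales above $\rho^2$.}
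We claim that for each fixed $y\in\cP_0$,
\begin{equation}\label{hs}
\E\Big\|\int_Ug_n'(u,y)\Theta_u\,du\Big\|_{\HS}^2\le CL .
\end{equation}
By the definition of $\cP$, the squared norm equals
\[
\sum_{j=0}^nw_j\sum_{I\in\cD_j}\Big\|\int_Ig_n'\,S(u-t_I)\,du\Big\|_{\HS}^2+\frac1{\delta_n}\sum_{I\in\cD_n}\Big\|\int_Ig_n'\,J_u1_{I^*}\,du\Big\|_{\HS}^2 .
\]
The second term is at most $\int_U|g_n'|_{Q_{3\delta_n}}^2du\le CL$, by \eqref{dom} and \eqref{g}.

For the first term fix $I\in\cD_j$. Since $\tau$ is constant on $[0,n]$, both $g_i$ and $g_i'$ are martingales in $i\le n$. For $j\le i\le n$ put
\[
N_i=\int_Ig_i'\,S(u-t_I)\,du,\qquad\beta_i(u)=\delta_i\,\E\|g_i'\,S(u-t_I)\|_{\HS}^2 .
\]
Lemma \ref{dec}(ii) gives $\beta_i\le c_0\E|g_i'|_{\Sigma_i}^2$, so $\beta_n\le2c_0$. For $i<n$ we have $\varphi_{i,u}=G_{\Sigma_i}\varphi_{i+1,u}$, and \eqref{bessel} gives $\beta_i\le c_0(\E|g_{i+1}|^2-\E|g_i|^2)$. Hence $\sum_i\beta_i\le3c_0$.

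Given $\cG_i$, the difference $g'_{i+1}(u,y)-g'_i(u,y)$ is a centred function of $Y_{i+1}(u)-Y_i(u)$. By Lemma \ref{dec}(i), these Gaussian increments are independent for $|u-u'|>\delta_i$. So \eqref{orth} gives $\E\|N_{i+1}-N_i\|_{\HS}^2\le10\int_I\beta_{i+1}$. Also $\E\|N_j\|_{\HS}^2\le\int_I\beta_j$. By orthogonality of martingale increments, $\E\|N_n\|_{\HS}^2\le30c_0\delta_j$. Summing over $I$ and $j$ proves \eqref{hs}.

The derivative of $y\mapsto\int_Ug_n(u,y)du$ is the restriction to $\cP_0$ of the operator in \eqref{hs}. By \eqref{centre}, \eqref{g} and $\tau_n\le\varrho^2\le C\tau_n$,
\begin{equation}\label{coarse}
\E\max_{y\in\cY}|\cI_n(y)-\cI_n(0)|^2\le C\rho^2L .
\end{equation}

\smallskip
\noindent{\it Step 3. The scales below $\rho^2$.}
Fix $\theta''>n$ and set
\[
\cS(y)=\int_n^{\theta''}\!\!\int_UR_{\tau_\theta}|g'_\theta(u,\cdot)|_{\Sigma_\theta(u)}^2(y)\,du\,d\theta,\qquad s=\E\max_{\cY}\cS<\infty .
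\]
By It\^o's formula, $\cI_{\theta''}-\cI_n$ is the field $\cM$ of Lemma \ref{max} for $v_\theta=\int_Ug'_\theta J_u\Pi_\theta^{1/2}du$. For $\theta\in[j,j+1)$, Lemma \ref{dec}(i) and \eqref{orth} give
\begin{equation}\label{v}
\|v_\theta\|_{\HS}^2\le2\delta_j\int_U|g'_\theta|_{\Sigma_\theta}^2du\le C\tau_\theta\int_U|g'_\theta|_{\Sigma_\theta}^2du .
\end{equation}
Thus $\cQ\le C\cS$, and Lemma \ref{max} gives
\begin{equation}\label{fine}
\E\max_{\cY}|\cI_{\theta''}-\cI_n|\le C\rho\sqrt s .
\end{equation}

To bound $s$, consider $q_\theta(y)=\int_UR_{\tau_\theta}|g_\theta(u,\cdot)|^2(y)\,du\in[0,L/2]$. Its integrand is the value of $G_{\tau_\theta\Xi}|\varphi_{\theta,u}|^2$ at $Y_\theta(u)+\pi\Theta_uy$. Write $\Delta_V=\mathrm{Tr}(\pi V\pi^*D^2)$. Since $\partial_\theta\varphi=-\frac12\Delta_{\Sigma+\dot\tau\Xi}\,\varphi$, we find
\begin{align*}
\big(\partial_\theta+\tfrac12\Delta_\Sigma\big)G_{\tau\Xi}|\varphi|^2
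&=G_{\tau\Xi}\Big(\tfrac12\Delta_{\Sigma+\dot\tau\Xi}|\varphi|^2-\langle\varphi,\Delta_{\Sigma+\dot\tau\Xi}\,\varphi\rangle\Big)\\
&=G_{\tau\Xi}\big(|\nabla\varphi|_\Sigma^2-|\dot\tau|\,|\nabla\varphi|_\Xi^2\big)
\ \ge\ \tfrac45G_{\tau\Xi}|\nabla\varphi|_\Sigma^2-\tfrac25\,5^{n-j}.
\end{align*}
The last step uses \eqref{dom2} and $|\nabla\varphi|_{V_\theta}^2\le2$. It\^o's formula for $q_\theta$ therefore gives
\[
\cS(y)\le L+2|\cM'(y)|,
\]
where $\cM'$ is the field of Lemma \ref{max} for $v_\theta=2\int_Ug_\theta^*g'_\theta J_u\Pi_\theta^{1/2}du$. As $|g_\theta|\le1$, this integrand also satisfies \eqref{v}, up to a factor $4$. Hence $s\le L+C\rho\sqrt s$, and so $s\le C(L+\rho^2)\le CL$.

Insert this in \eqref{fine} and let $\theta''\to\infty$. Together with \eqref{coarse}, this proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{avg}.}

\smallskip
\noindent{\it Step 1. Elementary $f$ and a finite set $\cZ\subset\cZ_{s,t}(\rho)$.}
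For $s\le a\le b\le t$ let
\[
\gamma_{a,b}=\max_{z\in\cZ}\Big|\int_a^b\big[f(u,Z_u+z_u)-f(u,Z_u)\big]du\Big| .
\]
The process $Z_{a+\cdot}$ is the sum of an $\cF_a$-measurable path and an independent copy of $Z$. So Lemma \ref{first} gives $\E[\gamma_{a,b}|\cF_a]\le C_1\rho\sqrt{b-a}$, with $C_1=C_1(M,K)$.

Fix $a<b$ and put $\beta=C_1\rho\sqrt{b-a}$. By discretization, $\E[\gamma_{\sigma,b}|\cF_\sigma]\le\beta$ for stopping times $\sigma\in[a,b]$. If $\sigma\le\sigma'\le b$, then $\gamma_{\sigma,\sigma'}\le\gamma_{\sigma,b}+\gamma_{\sigma',b}$, so $\E[\gamma_{\sigma,\sigma'}|\cF_\sigma]\le2\beta$. Let
\[
\sigma_0=a,\qquad\sigma_{i+1}=\inf\{u\ge\sigma_i:\gamma_{\sigma_i,u}\ge4\beta\}\wedge b .
\]
Markov's inequality gives $\P(\sigma_{i+1}<b\,|\,\cF_{\sigma_i})\le1/2$. Hence $\P(\gamma_{a,b}>4\beta i\,|\,\cF_a)\le2^{-i}$, and $\E[e^{\gamma_{a,b}/(8\beta)}|\cF_a]\le5$.

Now cut $[s,t]$ into $p$ equal intervals, so that $\beta=C_1\rho\sqrt{(t-s)/p}$. Subadditivity gives $\E e^{\gamma_{s,t}/(8\beta)}\le5^p$. Since $x^p\le p^pe^x$, we obtain $\|\gamma_{s,t}\|_p\le40p\beta$, as required.

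\smallskip
\noindent{\it Step 2. Borel $f$ and a countable set $\cZ$.}
Let $\cZ$ be finite and contain $0$. Let $\nu$ be the sum over $z\in\cZ$ of the images of $du\otimes\P$ under $(u,Z_u+z_u)$. Countably many elements of $E^*$ generate the Borel sets of $E$. Therefore every Borel $f$ with $|f|\le1$ is an $L^1(\nu)$-limit of elementary functions. The bound passes to such $f$, and then to countable $\cZ$ by monotone convergence.

\smallskip
\noindent{\it Step 3. The full supremum.}
Take a countable subset of $\cZ_{s,t}(\rho)$ which is dense for the uniform norm. For continuous $f$, the supremum over this subset is $\Gamma_{s,t}(f,\rho)$, so \eqref{avgeq} holds. If $O\subset[s,t]\times E$ is open, then $z\mapsto\int1_O(u,Z_u+z_u)du$ is lower semicontinuous. Its supremum can again be taken over the dense subset, and Step 2 gives
\begin{equation}\label{open}
\Big\|\sup_z\int_s^t1_O(u,Z_u+z_u)\,du\Big\|_p\le\Big\|\int_s^t1_O(u,Z_u)\,du\Big\|_p+C\rho\sqrt{p(t-s)} .
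\end{equation}

Let $f$ be Borel. By Lusin's theorem there is an open $O$ such that $f|_{O^c}$ is continuous and the first term on the right of \eqref{open} is as small as we wish. By Dugundji's extension theorem, $f|_{O^c}$ has a continuous extension $f_1$ with $|f_1|\le1$. Then
\[
\Gamma_{s,t}(f,\rho)\le\Gamma_{s,t}(f_1,\rho)+4\sup_z\int_s^t1_O(u,Z_u+z_u)\,du ,
\]
and \eqref{avgeq} follows with a larger constant.\qed

\section{Path-by-path uniqueness}

Fix $T>0$ and let $\mu$ be the law of $Z$ on $C([0,T];E)$. Given a path $\zeta$ in this space, consider the equation
\begin{equation}\label{diff}
z_t=S(t)z_0+\int_0^tS(t-u)\big[F(u,\zeta_u+z_u)-F(u,\zeta_u)\big]du
\end{equation}
for continuous $H$-valued $z$. We call $\zeta$ \emph{stable} if for each $\varepsilon>0$ there is $\delta>0$ with the following property: every solution of \eqref{diff} on an interval $[0,t_0]\subset[0,T]$ with $|z_0|\le\delta$ satisfies $\sup|z|\le\varepsilon$. In particular, $z_0=0$ then forces $z=0$.

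\begin{theorem}\label{stable}
Under Hypothesis \ref{hy}, there is a Borel set of full $\mu$-measure which consists of stable paths.
\end{theorem}

\begin{proof}
Set $F=0$ after time $T$ and take $\zeta=Z$. Solutions of \eqref{diff} are controlled paths. Fix an integer $m\ge3$ and put
\[
r=2^{-m},\qquad p=6\lceil\log m\rceil,\qquad L=L_m=\frac c{m\log m},
\]
where $c\in(0,1]$ will be chosen below. For $0<t-s\le1$ let $f^t(u,x)=S(t-u)F(u,x)$ and
\[
\Lambda(s,t)=MK+\max_{1\le l\le m}\frac{\Gamma_{s,t}(f^t,2^{-l})}{2^{-l}\sqrt{t-s}} .
\]
This is universally measurable in $(s,t,Z)$. By Theorem \ref{avg},
\begin{equation}\label{lam}
\|\Lambda(s,t)\|_p\le Cm^{1/p}\sqrt p\le C\sqrt{\log m}.
\end{equation}
If $z$ is a solution and $|z|\le r$ on $[s,t]$, then
\begin{equation}\label{inc}
|z_{s,t}|^2\le4\Lambda(s,t)^2\,(t-s)\,\big(r^2+m[z]_{s,t}^2\big).
\end{equation}
Indeed, let $\nu=\max(r,\sqrt m\,[z]_{s,t})$. If $\nu>1/2$, use $|z_{s,t}|\le MK(t-s)$. Otherwise choose $1\le l\le m$ with $\nu\le2^{-l}<2\nu$. Then $z\in\cZ_{s,t}(2^{-l})$, and $|z_{s,t}|\le\Gamma_{s,t}(f^t,2^{-l})$ by \eqref{diff}.

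\smallskip
\noindent{\it Step 1. The good event.}
A \emph{window} is an interval $I$ of length $L$ with left endpoint in $[0,T]\cap\frac L2\mathbb Z$. With integrals taken over $s<t$ in $I$, define
\[
U_1=\frac1{Lm}\iint_{t-s\ge r^2}\frac{\Lambda(s,t)^2}{t-s},\qquad
U_2=\Big(\frac1{L^2}\iint\Lambda(s,t)^6\Big)^{1/3},\qquad
U_3=\Big(\sum_{j\ge0}2^{-j/2}\Lambda_j\Big)^2 .
\]
Here $\Lambda_j$ is the maximum of $\Lambda$ over the $2^j$ dyadic subintervals of $I$ of length $2^{-j}L$. By \eqref{lam}, $\|\Lambda_j\|_p\le C2^{j/6}\sqrt{\log m}$. Minkowski's inequality then gives $\|U_i\|_{p/2}\le C\log m$ for $i=1,2,3$, with $C$ independent of $c$.

Put $C_2=eC$. Markov's inequality gives $\P(U_i>C_2\log m)\le m^{-3}$. There are $O(m\log m)$ windows. By the Borel--Cantelli lemma, almost surely there is $m_0$ such that
\begin{equation}\label{good}
L_m\,m\,U_i\le cC_2\qquad(i=1,2,3)
\end{equation}
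for all $m\ge m_0$ and all windows. This event depends only on $Z|_{[0,T]}$ and contains a Borel set of full $\mu$-measure. We fix a path in that set.

\smallskip
\noindent{\it Step 2. Small solutions grow slowly.}
Let $m\ge m_0$. Suppose that $[a,b]$ lies in a window and that a solution satisfies $|z|\le r$ on $[a,b]$. In the integral defining $[z]_{a,b}^2$, use $|z_{s,t}|\le MK(t-s)$ when $t-s<r^2$ and \eqref{inc} otherwise. This gives
\[
[z]_{a,b}^2\le M^2K^2Lr^2+4LmU_1r^2+4m\iint_{a<s<t<b}\frac{\Lambda(s,t)^2}{t-s}\,[z]_{s,t}^2 .
\]
By Fubini's theorem and H\"older's inequality, the last integral is at most
\[
[z]_{a,b}^2\ \sup_w\iint_{a<s<w<t<b}\frac{\Lambda(s,t)^2}{t-s}
\le[z]_{a,b}^2\,L^{2/3}U_2\,(2\sqrt L)^{2/3}\le2LU_2[z]_{a,b}^2 .
\]
By \eqref{good}, if $c=c(M,K)$ is small enough we obtain $[z]_{a,b}^2\le r^2$.

Up to its endpoints, $[a,b]$ is a union of consecutive dyadic subintervals $[s,t]$ of the window, with at most two of each length. Moreover $z_{a,b}=\sum S(b-t)z_{s,t}$. So \eqref{inc} and \eqref{good} give
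\[
|z_{a,b}|^2\le16M^2LU_3\,(1+m)r^2\le32M^2C_2\,c\,r^2\le r^2/16 ,
\]
after decreasing $c$. Hence $|z_b|\le M|z_a|+r/4$.

Choose an integer $q$ with $2^q\ge2M$. Every subinterval of $[0,T]$ of length at most $L_m/2$ lies in a window. Applying the last bound at the first time $|z|$ reaches $r$, we conclude that
\begin{equation}\label{double}
|z_a|\le2^{-m-q}\quad\Longrightarrow\quad|z_t|\le2^{-m}\ \text{ for }a\le t\le(a+L_m/2)\wedge t_0 .
\end{equation}

\smallskip
\noindent{\it Step 3. Iteration.}
Let $m\ge m_0$. Since $\sum_iL_{m+qi}=\infty$, there is $k$ with $\sum_{i=0}^{k-1}L_{m+qi}\ge2T$. Suppose $|z_0|\le2^{-m-qk}$. Apply \eqref{double} successively at the levels $m+q(k-1),\dots,m+q,m$. This gives $\sup|z|\le2^{-m}$, so the path is stable.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hy} and let $\eta:[0,\infty)\to E$ be continuous. There is a continuous $(\cF_t)$-adapted process $X$ such that, for almost every path of $Z$:

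{\rm(i)} $X$ solves \eqref{mild} on $[0,\infty)$;

{\rm(ii)} every solution of \eqref{mild} on any interval $[0,t_0]$ coincides there with $X$;

{\rm(iii)} for all $T,\varepsilon>0$ there is $\delta>0$ with the following property. If $h\in H$, $|h|\le\delta$, and $X'$ solves \eqref{mild} on $[0,T]$ with $\eta+S(\cdot)h$ in place of $\eta$, then $\sup_{t\le T}|X'_t-X_t|\le\varepsilon$.

In particular, strong existence and pathwise uniqueness hold for \eqref{sde} for every $x\in H$.
\end{theorem}

\begin{proof}
Replacing $F(t,x)$ by $F(t,\eta_t+x)$, we may assume $\eta=0$. Fix $T$ and let $\mathcal B$ be the Borel set of Theorem \ref{stable}. Define a Borel map of $C([0,T];E)$ into itself by
\[
\Upsilon(\zeta)_t=\zeta_t-\int_0^tS(t-u)F(u,\zeta_u)\,du .
\]
Thus $\zeta$ solves \eqref{mild} with noise path $\Upsilon(\zeta)$. Let $X'$ be another solution with the same noise path, possibly with $\eta=S(\cdot)h$. Then $z=X'-\zeta$ is a continuous $H$-valued solution of \eqref{diff} with $z_0=h$.

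Consequently, for every noise path in $\Upsilon(\mathcal B)$, statements (i)--(iii) hold on $[0,T]$. In particular $\Upsilon$ is injective on $\mathcal B$. By the Lusin--Souslin theorem \cite{Ke}, $\Upsilon(\mathcal B)$ is Borel and the inverse map is Borel.

It remains to show that $\mu(\Upsilon(\mathcal B))=1$. Let
\[
\frac{d\Q}{d\P}=\exp\Big(\int_0^T\langle F(u,Z_u),dW_u\rangle-\frac12\int_0^T|F(u,Z_u)|^2du\Big).
\]
By Girsanov's theorem, $W_t-\int_0^tF(u,Z_u)du$ is a cylindrical Wiener process under $\Q$. Its stochastic convolution is $\Upsilon(Z)$, which therefore has law $\mu$ under $\Q$. Hence $\mu(\Upsilon(\mathcal B))\ge\Q(Z\in\mathcal B)=1$.

For each $T$, the solution on $[0,T]$ is thus almost surely a Borel function of $Z|_{[0,T]}$. By uniqueness these solutions are consistent. The integer values of $T$ define $X$ on $[0,\infty)$, and taking $T=t$ shows that $X_t$ is $\cF_t$-measurable.
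\end{proof}

\section{Equations with locally bounded drift}

Since Theorem \ref{main} is a statement about individual paths, it can be localized directly.

\begin{theorem}\label{local}
Assume (i) and (ii) of Hypothesis \ref{hy}. Let $F:[0,\infty)\times E\to H$ be Borel and bounded on bounded sets, and let $\eta$ be continuous. There are a stopping time $\sigma\in(0,\infty]$ and an adapted process $X$ on $[0,\sigma)$ such that, almost surely:

{\rm(i)} $X$ solves \eqref{mild} on $[0,\sigma)$, and it is unbounded in $E$ if $\sigma<\infty$;

{\rm(ii)} if \eqref{mild} has a solution on $[0,t_0]$, then $t_0<\sigma$ and that solution is $X$.

If $|F(t,x)|\le c(1+|x|_E)$ for some $c$, then $\sigma=\infty$.
\end{theorem}

\begin{proof}
For $R\in\mathbb N$ let $X^R$ be the solution given by Theorem \ref{main} for the drift $F_R=F1_{\{t\le R,\,|x|_E\le R\}}$. Discard the union of the corresponding null sets. Put $\sigma_R=\inf\{t:|X^R_t|_E\ge R\}\wedge R$.

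If $R'>R$, then $X^R$ solves the equation with drift $F_{R'}$ on $[0,\sigma_R]$, so it equals $X^{R'}$ there. Thus $\sigma_R$ increases to a limit $\sigma$, and the $X^R$ define a process $X$ satisfying (i).

Let $X'$ be a solution on $[0,t_0]$ and take $R>t_0+\sup|X'|_E$. Then $X'$ solves the equation with drift $F_R$. Hence $X'=X^R$ on $[0,t_0]$ and $\sigma_R>t_0$. The last assertion follows from Gronwall's lemma.
\end{proof}

For example, take $H=L^2(0,1)$, let $E$ be the continuous functions vanishing at $0$ and $1$, and let $A$ be the Dirichlet Laplacian. Theorem \ref{local} then applies, for every initial datum in $E$, to
\[
\partial_tX=\partial_\xi^2X+b(X(t,\xi))+F_1(t,X(t,\cdot))(\xi)+\dot W .
\]
Here $\dot W$ is space-time white noise, $b:\R\to\R$ is any locally bounded Borel function, and $F_1$ is any bounded Borel map with values in $L^2(0,1)$.

\begin{remark}
Coloured noise $Q^{1/2}dW$ in a Hilbert space $E$ is covered by taking $H=Q^{1/2}E$. This requires, besides continuity of $Z$, that the drift be locally bounded in the norm of $H$ and that the semigroup restrict to a strongly continuous semigroup on $H$. The last condition holds when $Q$ commutes with $S(t)$. It fails for the degenerate hypoelliptic operators of \cite{Pr}, about which we make no claim.

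The null set in Theorem \ref{main} may depend on $\eta$. We do not know whether a single null set can serve for all initial data in $H$.
\end{remark}

\end{document}
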